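\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pa}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The asymptotic stability of periodic wave trains for the two-dimensional sine-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the periodic kink trains of the sine-Gordon equation in two space dimensions are nonlinearly asymptotically stable. Small, smooth, compactly supported perturbations decay almost like $t^{-1/2}$. For all times the solution is a phase modulation of the wave train, and the modulation scatters to free Bloch waves. The proof combines an explicit normal form transformation, dispersive estimates on hyperboloids, and an energy estimate which exploits the long wave character of the slowly decaying modes.
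\end{abstract}

\section{Introduction}

Slow modulations of periodic wave trains are formally described by Whitham's equations \cite{Wh74}. A classical example is the sine-Gordon equation
\begin{equation}\label{sg}
\pa_t^2u=\pa_x^2u+\pa_y^2u-\sin u,
\end{equation}
with $t,x,y,u(t,x,y)\in\R$. For every $k>0$ the equation $k^2\pa_\theta^2\mathcal U=\sin\mathcal U$ has an increasing solution with $\mathcal U(\theta+2\pi;k)=\mathcal U(\theta;k)+2\pi$. The ansatz
$$
u=\mathcal U(\varepsilon^{-1}\Theta(T,X,Y);k),\qquad (T,X,Y)=\varepsilon(t,x,y),\qquad k^2=\Theta_X^2+\Theta_Y^2-\Theta_T^2,
$$
with $0<\varepsilon\ll1$, leads to the Whitham equation
\begin{equation}\label{wh}
\pa_T(G(k)\Theta_T)=\pa_X(G(k)\Theta_X)+\pa_Y(G(k)\Theta_Y),\qquad G(k)=\int_0^{2\pi}(\pa_\theta\mathcal U)^2d\theta .
\end{equation}

Approximation theorems for such equations concern times of order $1/\varepsilon$. D\"ull, Sanei Kashani and Schneider \cite{DSS16} proved one for a Klein-Gordon-Boussinesq model. That model imitates the spectrum of a wave train: two curves of eigenvalues pass through the origin, and two others stay away from it.

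For dissipative systems much more is known. There, a stable wave train subject to a small localized perturbation remains a modulated wave train for all times, and the local wave number returns to its original value \cite{JNRZ14}. For conservative systems modulation theory gives no reason to expect this. Equation \eqref{wh} is a quasilinear wave equation in two space dimensions, and even small solutions of such equations in general break down in finite time \cite{Al99}. A global result has to use the dispersion which is neglected in \eqref{wh}, and it has to control the quadratic interaction of the long waves with all other modes.

We prove such a result for \eqref{sg}. A \emph{kink train} is a stationary solution $U=U(x)$ with
$$
U'=2\sqrt{\rho},\qquad \rho=m^2+\sin^2(U/2),\qquad m>0 .
$$
It satisfies $U(x+\ell)=U(x)+2\pi$ for some $\ell>0$. No restriction is imposed on $m$. With $b=\rho'/(2\rho)$, the one-dimensional linearized dynamics of the frequency and the wave number is generated by
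\begin{equation}\label{dirac}
\D=\begin{pmatrix}0&\pa_x+2b\\ \pa_x&0\end{pmatrix},
\end{equation}
which is skew-adjoint in $L^2(\rho\,dx)^2$. For $|y|<t$ we use the hyperbolic coordinates
$$
t=\tau\cosh\alpha,\qquad y=\tau\sinh\alpha ,
$$
and we write $\nabla=(\pa_t,\pa_x,\pa_y)$. Our result is as follows.

\begin{theorem}\label{main}
Let $U$ be a kink train, $R\ge1$, $t_0=R+1$ and $\kappa\in(0,1/2)$. Then there are $M\in\N$, $\delta_0>0$ and $C>0$ with the following property. Let $u_0,u_1$ be smooth, supported in $x^2+y^2\le R^2$, and
$$
\delta=\|u_0\|_{H^{2M}}+\|u_1\|_{H^{2M-1}}\le\delta_0 .
$$
Then the solution of \eqref{sg} with $(u,\pa_tu)|_{t=t_0}=(U+u_0,u_1)$ satisfies
\begin{equation}\label{decay}
\sup_{x,y}\big(|u-U|+|\nabla(u-U)|\big)\le C\delta\,t^{-1/2+\kappa},\qquad t\ge t_0 .
\end{equation}
Moreover, there is a unique smooth function $\eta$ with
\begin{equation}\label{ansatz}
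u(t,x+\eta(t,x,y),y)=U(x),\qquad t\ge t_0,
\end{equation}
and it has the following properties.
\begin{enumerate}
\item[(i)] We have $|\eta|+|\nabla\eta|\le C\delta\,t^{-1/2+\kappa}$.
\item[(ii)] For $|y|\le t/2$ we have $|\nabla\eta|\le C\delta\,t^{-5/6}$ and $|\pa_t\nabla\eta|\le C\delta\,t^{-1}$.
\item[(iii)] There is a $W_\infty\in H^1(\R_\alpha,L^2(\R_x)^2)$ such that for $\tau\ge t_0$
$$
\sup_{\alpha}\big\|\tau^{1/2}(\pa_\tau\eta,\pa_x\eta)-e^{\tau\D}W_\infty\big\|_{L^2(\R_x)}\le C\delta\,\tau^{-1/15}.
$$
\end{enumerate}
\end{theorem}

\begin{remark}{\rm
Up to the loss $\kappa$, the rate in \eqref{decay} is that of the linear wave equation in the plane. In Section \ref{secdisc} we extend \eqref{decay} to moving kink trains. These are the only spectrally stable periodic traveling waves of the sine-Gordon equation \cite{JMMP13}.}
\end{remark}

We now describe the proof. The ansatz \eqref{ansatz} turns \eqref{sg} into a quasilinear system for the derivatives of $\eta$. To leading order, $W=\tau^{1/2}(\pa_\tau\eta,\pa_x\eta)$ solves a one-dimensional system
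$$
\pa_\tau W=\D W+\tau^{-1/2}\,\D\,\mathcal Q(W,W),
$$
in which $\mathcal Q$ is bilinear and $\alpha$ is a parameter. The group $e^{\tau\D}$ decays like $\tau^{-1/3}$ for long waves and like $\tau^{-1/2}$ for all other modes. Neither rate makes the quadratic term integrable. This causes two difficulties.

The first is to prove decay at all. We find an explicit normal form transformation which eliminates the whole quadratic term. It contains $\eta$ itself and a second potential $P$ with $\pa_xP\approx\rho\,\pa_\tau\eta$, and so it is singular at the wave number zero. These two potentials are controlled by a separate estimate for the two-dimensional linearized problem.

The second is that the transformation and the one-dimensional approximation both lose derivatives. The highest derivatives therefore have to be bounded by an energy estimate. The usual one fails, since we only obtain the rate $\tau^{-5/6}$ for the derivatives of $\eta$. However, the modes which decay slowly also vary slowly in time. We use an energy whose growth is governed by \emph{time derivatives} of the coefficients, and these decay at the critical rate $\tau^{-1}$. The price is a factor $\tau^{1/6}$ for each $\alpha$-derivative, which the decay estimates can absorb.

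The following remarks place the result and the method in the literature.

\begin{remark}{\rm
Validity results for Whitham's equations on the time scale $1/\varepsilon$ can be found in \cite{DS09,DSS16,BKS20,BKZ21}. They allow for modulations of the wave number of order one. Theorem \ref{main} concerns small modulations, but for all times, and for a wave train which cannot be reduced to a constant state.}
\end{remark}

\begin{remark}{\rm
The nonlinear stability of Hamiltonian wave trains under localized perturbations is a long-standing problem, see the account in \cite{BdR26}. For cnoidal waves of the KdV equation, Rodrigues \cite{Ro18} proved linear asymptotic stability. Bukieda and de Rijk \cite{BdR26} proved their nonlinear stability up to phase modulation, without decay. Long-time asymptotics on periodic backgrounds have been obtained by inverse scattering, for instance in \cite{MT12}; no such method is available for \eqref{sg}. Scattering is known near constant states, for instance for the Gross-Pitaevskii equation in three dimensions \cite{GNT09}. A single planar $\phi^4$ kink is asymptotically stable in three dimensions \cite{Cu08a}, and the two-dimensional case is treated in \cite{kink26}. We know of no earlier asymptotic stability theorem in two dimensions for a wave train of a non-integrable Hamiltonian equation which is not reducible to a constant state.}
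\end{remark}

\begin{remark}{\rm
Several of our tools have a history. Putting the phase into the independent variable is standard in the dissipative theory \cite{JNRZ14}. Hyperboloids were introduced by Klainerman \cite{Kl85} and applied in the directions tangent to a kink by Cuccagna \cite{Cu08a}. Normal forms for Klein-Gordon equations go back to Shatah \cite{Sh85}. A cancellation in the quadratic terms for the single sine-Gordon kink on the line is used in \cite{LS23}. Dispersive estimates for Klein-Gordon equations with periodic potentials are proved in \cite{Cu08b}. The idea of absorbing terms which vary slowly in time into the energy is taken from \cite{ChS11,DSS16}.}
\end{remark}

\noindent\textbf{Notation.} We write $f\lesssim g$ if $f\le Cg$ with a constant depending only on $U$, $R$, $\kappa$ and the number of derivatives involved, and $f\simeq g$ if $f\lesssim g\lesssim f$. The mean value of an $\ell$-periodic function is denoted by $[f]$, and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. We abbreviate $L^2(\R_\alpha,L^p(\R_x))$ by $L^2L^p$, and similarly $L^2H^j$. We fix a number $\nu$ and integers $L,M,N$ with
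\begin{equation}\label{param}
\nu=\min\{10^{-3},\kappa/10\},\quad L\ge4+1/\kappa,\quad M\ge4+10(L+1)/\nu,\quad N=2M-3 .
\end{equation}

\section{The equations for the modulation}\label{seceq}

Let $m_1=m$, $m_2=(1+m^2)^{1/2}$, $S=m_1^2+m_2^2$ and $\mu=m_1^2m_2^2$. Then $m_1^2\le\rho\le m_2^2$ and $\cos U=S-2\rho$. From $b=U''/U'$ and $U''=\sin U$ we obtain
\begin{equation}\label{ids}
b^2=S-\rho-\frac\mu\rho,\qquad b'=\cos U-b^2=\frac\mu\rho-\rho .
\end{equation}

The nonlinearity of \eqref{sg} is globally Lipschitz, and the solution $u$ is global and smooth. By the finite speed of propagation, for $t\ge t_0$ the difference $u-U$ is supported in the cone
$$
\mathcal K=\{t\ge t_0,\ x^2+y^2\le(t-1)^2\}.
$$
On $\mathcal K$ we have $t-|y|\ge1$, $|x|\le\tau$ and $2t-1\le\tau^2$. In particular, $\mathcal K\cap\{\tau\le T\}$ is compact for every $T$. Let $\tau_0=t_0$. By the standard energy estimates on bounded time intervals, all derivatives of $u-U$ of order at most $N+1$ are $\mathcal O(\delta)$ on $\mathcal K\cap\{\tau\le\tau_0\}$.

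As long as $\pa_xu>0$, relation \eqref{ansatz} defines a unique smooth function $\eta$, which is supported in $\mathcal K$. For small $\delta$ this is the case for $\tau\le\tau_0$, and there the derivatives of $\eta$ of order at most $N+1$ are $\mathcal O(\delta)$.

To derive the equation for $\eta$, we call the original space variable $X=x+\eta$ for the moment, and set $J=1+\eta_x$. Multiplying \eqref{sg} by $u_X$ gives $\pa_tf^t+\pa_yf^y+\pa_Xf^X=0$ with
$$
f^t=u_tu_X,\qquad f^y=-u_yu_X,\qquad f^X=-\tfrac12(u_t^2-u_y^2+u_X^2)-\cos u .
$$
In the variables $(t,x,y)$ this conservation law reads
$$
\pa_t(Jf^t)+\pa_y(Jf^y)+\pa_x(f^X-\eta_tf^t-\eta_yf^y)=0 .
$$
Since $(u_t,u_X,u_y)=U'J^{-1}(-\eta_t,1,-\eta_y)$, we find
\begin{equation}\label{eta}
\pa_t\Big(\frac{\rho\eta_t}{J}\Big)-\pa_y\Big(\frac{\rho\eta_y}{J}\Big)
=\frac12\pa_x\Big(\rho\Big(1+\frac{\eta_t^2-\eta_y^2-1}{J^2}\Big)\Big).
\end{equation}
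We pass to hyperbolic coordinates and introduce
$$
q=(q_1,q_2,q_3)=\Big(\frac{\eta_\tau}J,\eta_x,\frac{\eta_\alpha}\tau\Big),\qquad
h(q)=\frac12\Big((1+q_2)q_1^2+\frac{q_2^2+q_3^2}{1+q_2}\Big).
$$
We also write $a=q_1$, $r=q_2$, and $h'=(h_1,h_2,h_3)$ for the gradient of $h$. Then $\eta_\tau=h_1$, and \eqref{eta} becomes
\begin{equation}\label{sys}
\pa_\tau q+\tau^{-1}Bq=\cL\,h'(q),
\end{equation}
where $B=\operatorname{diag}(1,0,1)$ and
$$
\cL f=\big((\pa_x+2b)f_2+\tau^{-1}\pa_\alpha f_3,\ \pa_xf_1,\ \tau^{-1}\pa_\alpha f_1\big).
$$
The operator $\cL$ is skew-symmetric in $L^2(\rho\,dx\,d\alpha)^3$. The function $F=h'(q)-q$ is analytic near $q=0$, with
\begin{equation}\label{F}
F_1=ar,\qquad F_2=\tfrac12(a^2-3r^2)+\widetilde F,\qquad
\widetilde F=-\tfrac12q_3^2+\mathcal O(|q|^3),\qquad F_3=-\frac{rq_3}{1+r}.
\end{equation}
In terms of $\cA=-(\pa_x+2b)\pa_x$, which is self-adjoint and nonnegative in $L^2(\rho\,dx)$, we have
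\begin{equation}\label{second}
\begin{split}
\pa_\tau\eta&=a+F_1,\\
\pa_\tau a+\tau^{-1}a&=-\cA\eta+\tau^{-2}\pa_\alpha^2\eta+(\pa_x+2b)F_2+\tau^{-1}\pa_\alpha F_3 .
\end{split}
\end{equation}

\section{The estimates for the linearized system}

\subsection{The dispersion of the Bloch waves}

The operator $\D$ has smooth periodic coefficients and an invertible leading matrix. Therefore
\begin{equation}\label{equiv}
\|f\|_{W^{j,p}}\simeq\sum_{i\le j}\|\D^if\|_{L^p},\qquad 1\le p\le\infty .
\end{equation}
The point of the next lemma is that the curves of eigenvalues have no inflection points except at $\omega=0$.

\begin{lemma}\label{lemdisp}
For $j\ge0$ and $t\ge0$ we have
$$
\langle t\rangle^{1/3}\|e^{t\D}f\|_{W^{j,\infty}}+\langle t\rangle^{1/2}\|\D e^{t\D}f\|_{W^{j,\infty}}
+\langle t\rangle^{1/4-\nu}\|e^{t\D}f\|_{W^{j,4}}\lesssim\|f\|_{W^{j+4,1}} .
$$
For $0<\lambda\le1$ we have
\begin{equation}\label{bern}
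\|\mathbf 1_{[0,\lambda]}(|\D|)f\|_{L^2}\lesssim\lambda^{1/2}\|f\|_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf i)} We first compute the Bloch waves by the classical method of squared eigenfunctions. For $\psi=\rho^{1/2}f$ the equation $\D f=i\omega f$ reads
\begin{equation}\label{ode}
\psi'=\mathcal M\psi,\qquad \mathcal M=\begin{pmatrix}b&i\omega\\ i\omega&-b\end{pmatrix}.
\end{equation}
It implies $(-\pa_x^2+\cos U)\psi_1=\omega^2\psi_1$. This Hill operator has the antiperiodic eigenfunctions $\sin(U/2)$ and $\cos(U/2)$, with eigenvalues $m_1^2$ and $m_2^2$. Both have one zero per period, so $(m_1^2,m_2^2)$ is its first spectral gap. Hence \eqref{ode} has no nontrivial bounded solution for $m_1<|\omega|<m_2$.

All other real $\omega$ are covered by the smooth curve
$$
\Gamma=\{(\omega,w)\in\R^2:\ w^2=(\omega^2-m_1^2)(\omega^2-m_2^2)\},
$$
which consists of an oval and two unbounded branches. Since $[b']=0$, we may define $\sigma=[\rho]=[\mu/\rho]\in(m_1^2,m_2^2)$. For $(\omega,w)\in\Gamma$ let
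$$
\Pi(x)=\frac1{2(\sigma-\omega^2)}\begin{pmatrix}\rho-\omega^2&w+ib\omega\\ w-ib\omega&\mu/\rho-\omega^2\end{pmatrix}.
$$
Using \eqref{ids} one checks that
$$
\Pi'=\mathcal M\Pi+\Pi\mathcal M^*,\qquad \det\Pi=0,\qquad \Pi\ge0,\qquad [\operatorname{tr}\Pi]=1 .
$$
Thus $\Pi=\Psi\Psi^*$ for a solution $\Psi$ of \eqref{ode} with $[|\Psi|^2]=1$. Since $\Pi$ is periodic, $\Psi(x+\ell)=e^{ik\ell}\Psi(x)$ with a real $k$, and $e^{ik\ell}$ depends smoothly on the point of $\Gamma$.

For $w\ne0$ the solutions belonging to $(\omega,\pm w)$ are linearly independent, so we have found all Bloch waves. By the Floquet-Bloch expansion, for bounded $g$ with compact support the operator $\rho^{1/2}g(-i\D)\rho^{-1/2}$ has the kernel
\begin{equation}\label{kernel}
\frac1{2\pi}\int_\Gamma g(\omega)\Psi(x)\Psi(x')^*\,|dk| .
\end{equation}

{\bf ii)} Let a dot denote differentiation along $\Gamma$. Equation \eqref{ode} gives
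$(\overline\Psi_1\dot\Psi_2+\overline\Psi_2\dot\Psi_1)'=i\dot\omega|\Psi|^2$.
Integration over a period yields $\dot\omega=2\dot k\operatorname{Re}\Pi_{12}$, that is,
$$
dk=(\sigma-\omega^2)\frac{d\omega}w .
$$
This form is smooth and has no zeros on $\Gamma$, so $k$ is a regular parameter. Also $d\omega/dk$ is bounded, and
$$
\frac{d^2\omega}{dk^2}=\frac12\frac d{d\omega}\frac{w^2}{(\sigma-\omega^2)^2}
=\omega\,\frac{(S-2\sigma)\omega^2+S\sigma-2\mu}{(\omega^2-\sigma)^3}.
$$
By \eqref{ids} we have $S-2\sigma=[b^2]>0$. By the Cauchy-Schwarz inequality $\sigma^2=[\rho][\mu/\rho]\ge\mu$, and so $S\sigma>2\sigma^2\ge2\mu$. Consequently
\begin{equation}\label{curv}
|d^2\omega/dk^2|\simeq|\omega|\langle\omega\rangle^{-4}\qquad\text{on }\Gamma .
\end{equation}

{\bf iii)} Let $\Phi$ be the fundamental matrix of \eqref{ode} with $\Phi(0)=I$. For $x=x_0+j_1\ell$ and $x'=x_0'+j_2\ell$, with integers $j_1,j_2$ and $x_0,x_0'\in[0,\ell)$, we have
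$$
\Psi(x)\Psi(x')^*=e^{ik(j_1-j_2)\ell}\,\Phi(x_0)\Pi(0)\Phi(x_0')^* .
$$
The $\omega$-dependent part of $\mathcal M$ is skew-Hermitian. Hence $\Phi$ and $\pa_\omega\Phi$ are bounded on $[0,\ell]$, uniformly in $\omega$. It follows that $\Phi(x_0)\Pi(0)\Phi(x_0')^*$ and its $k$-derivative are uniformly bounded on $\Gamma$.

Let $I_\lambda=(\lambda/2,\lambda]$ for dyadic $\lambda\le1$, and $I_\lambda=(\lambda-1,\lambda]$ for integers $\lambda\ge2$. The set $\{|\omega|\in I_\lambda\}$ consists of boundedly many arcs of $\Gamma$, of $k$-length $\lesssim\min\{\lambda,1\}$. The trivial bound for \eqref{kernel} therefore gives
$\|\mathbf 1_{I_\lambda}(|\D|)\|_{L^1\to L^2}^2\lesssim\min\{\lambda,1\}$,
and \eqref{bern} follows.

Set $T_\lambda=e^{t\D}(1-\D^2)^{-2}\mathbf 1_{I_\lambda}(|\D|)$. Van der Corput's lemma \cite[Ch.~VIII]{St93} states that
$$
\Big|\int_Ie^{i\phi}g\,dk\Big|\lesssim\big(\inf_I|\phi''|\big)^{-1/2}\big(\|g\|_{L^\infty(I)}+\|g'\|_{L^1(I)}\big)
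$$
for an interval $I$ and a real phase $\phi$. With \eqref{kernel} and \eqref{curv} it gives
$$
\|T_\lambda\|_{L^1\to L^\infty}+\lambda^{-1}\|\D T_\lambda\|_{L^1\to L^\infty}\lesssim
\begin{cases}\min\{\lambda,(t\lambda)^{-1/2}\},&\lambda\le1,\\ \langle t\rangle^{-1/2}\lambda^{-5/2},&\lambda\ge2.\end{cases}
$$
Interpolation with the $L^2$-bound shows that $\|T_\lambda\|_{L^1\to L^4}$ is $\lesssim\min\{\lambda^{3/4},t^{-1/4}\}$ for $\lambda\le1$, and $\lesssim\langle t\rangle^{-1/4}\lambda^{-3}$ for $\lambda\ge2$. Summation over $\lambda$ gives the rates $\langle t\rangle^{-1/3}$, $\langle t\rangle^{-1/2}$ and $\langle t\rangle^{-1/4}\log(2+t)$. The lemma now follows from \eqref{equiv}.
\end{proof}

\subsection{The estimate for the phase}

For very long waves the term $\tau^{-2}\pa_\alpha^2\eta$ in \eqref{second} is not a perturbation. We therefore introduce the self-adjoint operators
$$
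\Lambda=(1-\pa_\alpha^2)^{1/2},\qquad \Omega(\tau)=(\cA+\tau^{-2}\Lambda^2)^{1/2}
$$
in $L^2(\rho\,dx\,d\alpha)$. The matrix $-\D^2$ is diagonal with first entry $\cA$. Hence the operators
\begin{equation}\label{riesz}
\tau^{-1}\Omega^{-1},\qquad \tau^{-1}\Lambda\Omega^{-1},\qquad \pa_x\Omega^{-1},\qquad \Omega^{-1}(\pa_x+2b)
\end{equation}
are entries of uniformly bounded functions of $\D$ and $\pa_\alpha$. By \eqref{equiv} they are bounded on each $L^2H^j$, uniformly in $\tau$. They commute with $\pa_\alpha$.

\begin{lemma}\label{lemphase}
Let $\eta,a,F$ be smooth, compactly supported for each $\tau$, and zero for $|x|>\tau$. If they satisfy \eqref{second}, then
\begin{multline*}
\tau^{1/2-\nu}\|(\eta,\Omega^{-1}a)(\tau)\|_{L^2H^j}\\
\lesssim\|\Lambda^{1/2}(\eta,a)(\tau_0)\|_{L^2H^j}+\int_{\tau_0}^\tau s^{1/2}\|\Lambda^{1/2}F(s)\|_{L^2H^j}\,ds .
\end{multline*}
\end{lemma}

\begin{proof}
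In the joint spectral representation $\cA=\omega^2$, $\omega\ge0$, $\pa_\alpha=i\xi$, the homogeneous equation is
$$
\eta''+\tau^{-1}\eta'+(\omega^2+\tau^{-2}\xi^2)\eta=0 .
$$
We claim that $\mathcal I=\tau(\Omega|\eta|^2+\Omega^{-1}|\eta'|^2)$ satisfies
\begin{equation}\label{adiab}
\mathcal I(\tau)\lesssim(\tau/s)^\nu\,\mathcal I(s),\qquad \tau\ge s,
\end{equation}
uniformly in $\omega$ and $\xi$.

While $\omega\tau\le\langle\xi\rangle$ we use
$\mathcal I_1=\tau^2|\eta'|^2+(\nu^2+\xi^2+\omega^2\tau^2)|\eta|^2\simeq\langle\xi\rangle\mathcal I$. It satisfies
$$
\mathcal I_1'=2\nu^2\operatorname{Re}(\overline\eta\eta')+2\omega^2\tau|\eta|^2
\le\Big(\frac\nu\tau+\frac{2\omega^2\tau}{\nu^2+\xi^2}\Big)\mathcal I_1 .
$$
The integral of the last fraction over this range is at most $\nu^{-2}$. For $\omega\tau\ge\langle\xi\rangle$ we set $\chi=\tau^{1/2}\eta$. Then
$\mathcal I_2=|\chi'|^2+(\omega^2+\tau^{-2}(\xi^2+\frac14))|\chi|^2\simeq\omega\mathcal I$
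is non-increasing. This proves \eqref{adiab}.

Thus, from time $s$ to time $\tau$, the quantity $|\eta|+\Omega^{-1}|a|$ is multiplied by at most a constant times
\begin{equation}\label{mult}
\tau^{\nu/2}\Big(\frac{s\,\Omega(s)}{\tau\,\Omega(\tau)}\Big)^{1/2}
\le\tau^{\nu/2}\Big(\frac s\tau\Big)^{1/2}\Big(1+\frac{\langle\xi\rangle}{s\max\{\omega,1/\tau\}}\Big)^{1/2}.
\end{equation}
In Duhamel's formula it suffices to apply this multiplier to the functions
$$
f=F_1,\qquad f=\cA^{-1/2}(\pa_x+2b)F_2,\qquad f=F_3
$$
at time $s$. The second one is the first component of $|\D|^{-1}\D(0,F_2)$. Hence in all three cases $\|f\|_{H^j}\lesssim\|F\|_{H^j}$. Moreover, \eqref{bern} and the support condition give
$$
\|\mathbf 1_{\{\omega\le\lambda\}}f\|_{L^2}^2\lesssim\lambda\|F\|_{L^1}^2\lesssim\lambda s\|F\|_{L^2}^2,\qquad\lambda\le1 .
$$
Summing over dyadic $\lambda$ between $1/\tau$ and $1$ we obtain
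$$
\|\max\{\omega,1/\tau\}^{-1/2}f\|_{H^j}^2\lesssim s\log\tau\,\|F\|_{H^j}^2 .
$$
We use this with $\Lambda^{1/2}F$ in place of $F$ and integrate in $\alpha$. So the last factor in \eqref{mult}, applied to $f$, has $L^2H^j$-norm $\lesssim(\log\tau)^{1/2}\|\Lambda^{1/2}F\|_{L^2H^j}$. The initial data are treated in the same way, since $\Omega(\tau_0)^{-1}\le\tau_0$.
\end{proof}

\section{The functional analytic set-up and the energy estimates}

\subsection{The norms}

The first $L$ derivatives with respect to $\alpha$ will be free, and each further one will cost a factor $\tau^{1/6}$. Accordingly, at time $\tau$ we set
$$
|f|_{p,j}=\max_{i+l\le j}\tau^{-c(l)}\|\pa_x^i\pa_\alpha^lf\|_{L^2L^p},\qquad c(l)=\tfrac16\max\{l-L,0\}.
$$

\begin{lemma}\label{lemnorm}
The following estimates hold uniformly in $\tau\ge1$.
\begin{enumerate}
\item[a)] $|fg|_{p,j}\lesssim|f|_{p_1,j}|g|_{p_2,j}$ if $1/p=1/p_1+1/p_2$ and $j\ge1$.
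\item[b)] $|\pa_\alpha f|_{p,j}\le\tau^{1/6}|f|_{p,j+1}$, and $|f|_{p_1,j}\lesssim|f|_{p,j+1}$ for $p_1\ge p$.
\item[c)] $|f|_{p,j}\lesssim\tau^{1/p-1/p_1}|f|_{p_1,j}$ for $p_1\ge p$, if $f=0$ for $|x|>\tau$.
\item[d)] $|f|_{p,j}\lesssim|f|_{p,j_0}^{1-\theta}|f|_{p,j_1}^{\theta}$ if $L\le j_0\le j\le j_1$ and $j=(1-\theta)j_0+\theta j_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a), consider a term of Leibniz' formula whose factors carry $l_1\le l_2$ derivatives in $\alpha$. If $l_2\ge1$, we estimate the first factor in $L^\infty(\R_\alpha)$ at the cost of one more $\alpha$-derivative, and use $c(l_1+1)+c(l_2)\le c(l_1+l_2)$. If $l_2=0$, we do this with the factor having fewer $x$-derivatives, and use $c(1)=0$.

Assertions b) and c) follow from the definition and from Sobolev's and H\"older's inequalities in $x$.

For d), observe that $|f|_{p,j}$ is the maximum over $l\le L$ of the Sobolev norms of order $j-l$ of $\pa_\alpha^lf$, formed with $\pa_x$ and $\tau^{-1/6}\pa_\alpha$. After rescaling $\alpha$, d) is the usual interpolation inequality. Its proof by mollification works in every translation invariant norm.
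\end{proof}

We argue by continuity. Let $K\ge1$, $K^2\delta\le1$, and let $\delta$ be small, so that $K\delta\le\delta^{1/2}$ is small as well. Until the argument is closed in Section \ref{secfinal}, we assume that for $\tau_0\le\tau\le T$ we have $\pa_xu>0$ and
\begin{equation}\label{boot}
\tau^{3/4-\nu}|q|_{4,M}+\tau^{5/6}|q|_{\infty,M}+\tau\,|\D(a,r)|_{\infty,M}\le K\delta .
\end{equation}
All implicit constants will be independent of $K$, $\delta$ and $T$.

\subsection{The energy estimates}

For $\beta=(j,l)$ let $Z^\beta=\tau^{-l/6}\pa_\tau^j\pa_\alpha^l$. These operators obey Leibniz' rule.

\begin{lemma}\label{lempoint}
Let $i+|\beta|\le M-1$. Then $|\pa_x^iq|\lesssim K\delta\tau^{-5/6}$, and $|\pa_x^iZ^\beta q|\lesssim K\delta\tau^{-1}$ if $\beta\ne0$.
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$, assumption \eqref{boot} and Sobolev's inequality in $\alpha$ give the bound $K\delta\tau^{-5/6+c(l+1)-l/6}$. This suffices, since $c(1)=0$ and $c(l+1)\le(l-1)/6$ for $l\ge1$.

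For $j\ge1$ we write \eqref{sys} as
$$
\pa_\tau q=(\D(a,r),0)+(\D(F_1,F_2),0)+\tau^{-1}\pa_\alpha(h_3,0,h_1)-\tau^{-1}Bq
$$
and apply $\pa_x^iZ^{(j-1,l)}$. By the induction hypothesis the last three terms contribute $\mathcal O(K\delta\tau^{-5/3})$. The first one contributes $\mathcal O(K\delta\tau^{-1})$. This follows from the induction hypothesis if $(j-1,l)\ne0$, and from the third term of \eqref{boot} otherwise.
\end{proof}

\begin{lemma}\label{lemenergy}
For $i+|\beta|\le N$ we have $\|\pa_x^iZ^\beta q\|_{L^2L^2}\lesssim\delta\tau^{1/2}$.
\end{lemma}

\begin{proof}
Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\rho\,dx\,d\alpha)$. Since $h''(0)=I$ and $q$ is small,
$$
E=\iint\rho\,h(q)\,dx\,d\alpha+\sum_{1\le|\beta|\le N}\big(h''(q)Z^\beta q,Z^\beta q\big)\simeq\sum_{|\beta|\le N}\|Z^\beta q\|^2 .
$$
In a product of derivatives of $q$ of total order at most $N+1$, all factors except one of highest order have order at most $(N+1)/2=M-1$. We always estimate these factors by Lemma \ref{lempoint}, and the remaining one in $L^2$.

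{\bf i)} The first two equations of \eqref{sys} and the identity $\pa_xq_3=\tau^{-1}\pa_\alpha r$ determine $\pa_x(h_1,h_2,q_3)$. The map $q\mapsto(h_1,h_2,q_3)$ has derivative $I$ at $q=0$. Hence
$$
\pa_xq=A_0(q)\pa_\tau q+\tau^{-1}A_1(q)\pa_\alpha q+\big(\tau^{-1}A_2(q)+bA_3(q)\big)q
$$
with smooth matrices $A_0,\dots,A_3$. Differentiation and induction on $i$ give
\begin{equation}\label{ell}
\|\pa_x^iZ^\beta q\|\lesssim E^{1/2},\qquad i+|\beta|\le N .
\end{equation}

{\bf ii)} Let $\beta=(j,l)$ with $1\le|\beta|\le N$, and let $z=Z^\beta q$. By \eqref{sys},
\begin{equation}\label{zeq}
\pa_\tau z+\tau^{-1}\big(B+\tfrac l6\big)z=\cL(h''(q)z)+\cL C_\beta+G_\beta,\qquad C_\beta=Z^\beta h'(q)-h''(q)z .
\end{equation}
Here $G_\beta$ collects the terms in which $\pa_\tau$ falls on a coefficient $\tau^{-1}$ of \eqref{sys}. These terms contain a factor $\tau^{-2}$, at most $N$ derivatives, and at most $l+1$ derivatives in $\alpha$. So $\|G_\beta\|\lesssim\tau^{-11/6}E^{1/2}$.

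By the chain rule, each term of $C_\beta$ contains at least two factors $Z^{\beta'}q$ with $\beta'\ne0$. Hence each term of $\cL C_\beta$ has total order at most $N+1$, has no factor of order above $N$, and has at least two factors $\pa_x^iZ^{\beta'}q$ with $\beta'\neq0$. At least one of those two is estimated pointwise. Lemma \ref{lempoint} and \eqref{ell} give
$$
\|\cL C_\beta\|\lesssim K\delta\tau^{-1}E^{1/2}.
$$

{\bf iii)} We take the scalar product of \eqref{zeq} with $h''(q)z$, and that of \eqref{sys} with $h'(q)$. The leading terms vanish because $\cL$ is skew-symmetric. The terms containing $B$ and $l/6$ have a favorable sign, up to an error $\mathcal O(\tau^{-1}\|q\|_{L^\infty}E)$. Finally, $|\pa_\tau h''(q)|\lesssim K\delta\tau^{-1}$ by Lemma \ref{lempoint}. Thus
$$
\frac{d}{d\tau}E\le C\big(K\delta\tau^{-1}+\tau^{-11/6}\big)E .
$$
Since $E(\tau_0)\lesssim\delta^2$ and $CK\delta\le1$, Gronwall's inequality gives $E\lesssim\delta^2\tau$. Together with \eqref{ell} this is the assertion.
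\end{proof}

We can now afford a fixed loss of derivatives. Let $A=\Omega^{-1}a$.

\begin{lemma}\label{lemhigh}
We have
\begin{gather}
|q|_{4,M+10}+|q|_{\infty,M+9}\lesssim K\delta\tau^{-3/4+2\nu},\qquad |q|_{2,M+10}\lesssim K\delta\tau^{-1/2+2\nu},\label{qhigh}\\
|F|_{2,M+9}\lesssim\delta\tau^{-3/2+4\nu},\label{Fest}\\
|(\eta,A)|_{2,M+8}\lesssim\delta\tau^{-5/12+5\nu},\qquad |q_3|_{2,M+7}\lesssim\delta\tau^{-5/4+5\nu}.\label{etaest}
\end{gather}
Moreover, for $i\le L$ and $l\le L-2$,
\begin{equation}\label{line}
\sup_\alpha\|\pa_x^i\pa_\alpha^l\eta\|_{L^2(\R_x)}\lesssim\delta\tau^{-1/2+5\nu}.
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lemenergy} gives $|q|_{4,N-1}\lesssim|q|_{2,N}\lesssim\delta\tau^{1/2+L/6}\le\delta\tau^L$. We interpolate this with \eqref{boot} by Lemma \ref{lemnorm} d), with $\theta=10/(M-4)$. Since $\theta(L+1)\le\nu$ by \eqref{param}, we obtain the bound for $|q|_{4,M+10}$. The rest of \eqref{qhigh} follows from Lemma \ref{lemnorm} b) and c).

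The power series of $F$ starts with quadratic terms, and $|q|_{\infty,M+9}$ is small. So Lemma \ref{lemnorm} a) gives $|F|_{2,M+9}\lesssim|q|_{4,M+9}^2$. This implies \eqref{Fest}, as $K^2\delta\le1$.

Next we apply Lemma \ref{lemphase} to $\pa_\alpha^l(\eta,a,F)$. By interpolation in $\alpha$,
$$
\|\Lambda^{1/2}\pa_\alpha^lF(s)\|_{L^2H^i}\lesssim s^{(c(l)+c(l+1))/2}|F|_{2,i+l+1}.
$$
The exponent is at most $c(l)+1/12$. This gives the bound for $(\eta,A)$, and then the one for $q_3=\tau^{-1}\pa_\alpha\eta$. For $l\le L-1$ the exponent is zero, and Sobolev's inequality in $\alpha$ yields \eqref{line}.
\end{proof}

\section{The normal form transformation}

\subsection{The elimination of the quadratic terms}

Let $V=(a+\eta/(2\tau),r)$. From \eqref{second} and $r=\eta_x$ we obtain
\begin{equation}\label{Veq}
\Big(\pa_\tau+\frac1{2\tau}-\D\Big)V=\D\big(ar,\tfrac12(a^2-3r^2)\big)+(\mathcal R_0,0),
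\end{equation}
where
$$
\mathcal R_0=\tau^{-2}\big(\pa_\alpha^2-\tfrac14\big)\eta+\tau^{-1}\big(\pa_\alpha F_3+\tfrac12F_1\big)+(\pa_x+2b)\widetilde F .
$$
The first term on the right hand side of \eqref{Veq} is removed by the following identity, which is the heart of the proof.

\begin{lemma}\label{lemnf}
Let $\eta,a,P$ be smooth functions and $r=\eta_x$. Define $n=(n_1,n_2)$ by
\begin{equation}\label{nf}
n_1=-\eta\,(a_x+ba+P),\qquad n_2=-r^2-\eta\,(r_x+br)-\frac{\mu\eta^2+P^2}{2\rho},
\end{equation}
and let
$$
e_0=\eta_\tau-a,\qquad e_1=P_x-\rho a,\qquad e_2=P_\tau-\rho r,\qquad e_3=a_\tau-(\pa_x+2b)r .
$$
Then
$$
(\pa_\tau-\D)n=-\D\big(ar,\tfrac12(a^2-3r^2)\big)+\mathcal B,
$$
where
\begin{align*}
\mathcal B_1&=-(a_x+ba+P)e_0+\rho^{-1}Pe_1-\eta e_2-\eta(\pa_x+b)e_3,\\
\mathcal B_2&=-(r_x+br+\mu\rho^{-1}\eta)e_0-2r\pa_xe_0-\eta(\pa_x+b)\pa_xe_0+\eta e_1-\rho^{-1}Pe_2 .
\end{align*}
\end{lemma}

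\begin{proof}
We differentiate \eqref{nf} and express $\eta_\tau$, $r_\tau$, $a_\tau$, $P_x$ and $P_\tau$ by means of $e_0,\dots,e_3$. The terms which contain some $e_i$ make up $\mathcal B$. Omitting them, and using $\pa_x+2b=\rho^{-1}\pa_x\rho$, we find
\begin{align*}
\pa_\tau n_1&=-aa_x-ba^2-\eta\big(r_{xx}+3br_x+(2b'+2b^2+\rho)r\big)-Pa,\\
(\pa_x+2b)n_2&=-3rr_x-3br^2-\eta\big(r_{xx}+3br_x+(b'+2b^2+\mu/\rho)r\big)-Pa,\\
\pa_\tau n_2&=-2ra_x-ar_x-bar-\eta\big(a_{xx}+ba_x+(\mu/\rho)a\big)-Pr,\\
\pa_xn_1&=-ra_x-bar-\eta\big(a_{xx}+ba_x+(b'+\rho)a\big)-Pr .
\end{align*}
By \eqref{ids} we have $b'+\rho=\mu/\rho$. Hence the first line minus the second is $-\frac12(\pa_x+2b)(a^2-3r^2)$, and the third minus the fourth is $-\pa_x(ar)$.
\end{proof}

\subsection{The second potential and estimates for the residual}

An exact primitive of $\rho a$ would in general not be square integrable. Instead we choose
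$$
P=-\rho\,\pa_x\Omega^{-2}a=-\rho\,\pa_x\Omega^{-1}A .
$$

\begin{lemma}\label{lemP}
We have $|P|_{2,M+8}\lesssim\delta\tau^{-5/12+5\nu}$ and $|e_i|_{2,M+6}\lesssim K\delta\tau^{-5/4+5\nu}$ for $i=0,\dots,3$. Moreover,
\begin{equation}\label{nest}
|n|_{1,M+4}\lesssim\delta\tau^{-5/6+10\nu},\qquad |n|_{\infty,M+1}\lesssim\delta\tau^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We use $\cA=\Omega^2-\tau^{-2}\Lambda^2$, $\pa_\tau(\Omega^{-2})=2\tau^{-3}\Lambda^2\Omega^{-4}$, and \eqref{second}. This gives
\begin{align*}
e_0&=F_1,\\
e_1&=-\rho\,(\tau^{-1}\Lambda\Omega^{-1})\,\tau^{-1}\Lambda A,\\
e_2&=-\rho\,\pa_x\Omega^{-1}\Big(\tau^{-1}(2\tau^{-2}\Lambda^2\Omega^{-2}-1)A\\
&\hspace{3.2cm}+\Omega^{-1}\big(\tau^{-2}\eta+(\pa_x+2b)F_2+\tau^{-1}\pa_\alpha F_3\big)\Big),\\
e_3&=-\tau^{-1}a+\tau^{-2}\pa_\alpha^2\eta+(\pa_x+2b)F_2+\tau^{-1}\pa_\alpha F_3 .
\end{align*}
The bounds for $P$ and the $e_i$ follow from Lemma \ref{lemhigh} and the boundedness of the operators \eqref{riesz}. The largest contribution is $|e_1|_{2,M+6}\lesssim\tau^{-5/6}|A|_{2,M+7}$. Lemma \ref{lemnorm} a) and $K^2\delta\le1$ then give the first bound in \eqref{nest}.

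For the second one we apply the Gagliardo-Nirenberg inequality
$\|f\|_{L^\infty}\lesssim\|f\|_{L^2}^{3/5}\|f_x\|_{L^4}^{2/5}$
in $x$, and H\"older's inequality in $\alpha$. Since $\eta_x=r$ and $P_x=\rho a+e_1$, we get
$$
|(\eta,P)|_{\infty,M+2}\lesssim K\delta\,\tau^{\frac35(-\frac5{12}+5\nu)+\frac25(-\frac34+2\nu)}\le K\delta\tau^{-1/2}.
$$
By \eqref{qhigh} the same bound holds for $a$ and $r$. Since $n$ is quadratic, the assertion follows.
\end{proof}

The transformed variable is
$$
W=\tau^{1/2}(V+n).
$$
By \eqref{Veq} and Lemma \ref{lemnf} it satisfies
\begin{equation}\label{Weq}
\pa_\tau W=\D W+\tau^{1/2}\mathcal R,\qquad \mathcal R=(\mathcal R_0,0)+\mathcal B+\frac n{2\tau}.
\end{equation}

\begin{lemma}\label{lemres}
We have $\tau^{1/2}|\mathcal R|_{1,M+4}\lesssim\delta\tau^{-1-1/15}$.
\end{lemma}

\begin{proof}
Lemmas \ref{lemnorm}, \ref{lemhigh} and \ref{lemP}, together with \eqref{F} and $K^2\delta\le1$, give
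\begin{align*}
|\tau^{-2}(\pa_\alpha^2-\tfrac14)\eta|_{1,M+4}&\lesssim\tau^{-2+\frac13+\frac12}|\eta|_{2,M+6}\lesssim\delta\tau^{-19/12+5\nu},\\
|\tau^{-1}(\pa_\alpha F_3+\tfrac12F_1)|_{1,M+4}&\lesssim\tau^{-1+\frac16+\frac12}|F|_{2,M+5}\lesssim\delta\tau^{-11/6+4\nu},\\
|\widetilde F|_{1,M+5}&\lesssim|q_3|_{2,M+5}^2+|q|_{4,M+5}^2|q|_{2,M+5}\lesssim\delta\tau^{-2+6\nu},\\
|\mathcal B|_{1,M+4}&\lesssim|(\eta,P,a,r)|_{2,M+5}\max_i|e_i|_{2,M+6}\lesssim\delta\tau^{-5/3+10\nu},\\
|\tau^{-1}n|_{1,M+4}&\lesssim\delta\tau^{-11/6+10\nu}.
\end{align*}
Since $\nu\le10^{-3}$, all exponents are smaller than $-3/2-1/15$.
\end{proof}

\section{The transformed equations and the final decay estimates}\label{secfinal}

We now prove Theorem \ref{main}.

\medskip
{\bf i) Closing the continuity argument.} We have $|W(\tau_0)|_{1,M+4}\lesssim\delta$. For each $\alpha$ we apply Duhamel's formula and Lemma \ref{lemdisp} to the $\alpha$-derivatives of \eqref{Weq}, and then take the $L^2$-norm in $\alpha$. The weights $\tau^{-c(l)}$ are non-increasing, and
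$$
\int_{\tau_0}^\tau\langle\tau-s\rangle^{-\gamma}s^{-1-1/15}ds\lesssim\tau^{-\gamma},\qquad 0\le\gamma\le\tfrac12 .
$$
Hence Lemma \ref{lemres} yields
\begin{equation}\label{West}
\tau^{1/4-\nu}|W|_{4,M}+\tau^{1/3}|W|_{\infty,M}+\tau^{1/2}|\D W|_{\infty,M}\lesssim\delta .
\end{equation}
We return to $q$ by means of
$$
(a,r)=\tau^{-1/2}W-n-\big(\eta/(2\tau),0\big).
$$
By \eqref{nest}, \eqref{etaest} and H\"older's inequality, the functions $n$, $\eta/\tau$ and $q_3$ are $\mathcal O(\delta\tau^{-1})$ in the norm $|\cdot|_{\infty,M+1}$, and $\mathcal O(\delta\tau^{-3/4})$ in the norm $|\cdot|_{4,M}$. So the left hand side of \eqref{boot} is at most $C_*\delta$, where $C_*\ge1$ does not depend on $K$ or $T$. By Section \ref{seceq} we may assume that this bound holds at $\tau=\tau_0$.

We choose $K=2C_*$ and then $\delta_0$ small. Under \eqref{boot} we have $1/2\le J\le2$, so $\pa_xu=U'/J\ge m$. Since $\mathcal K\cap\{\tau\le T+1\}$ is compact, both $\pa_xu>0$ and \eqref{boot} persist beyond $T$. Hence they hold for all $\tau\ge\tau_0$, and so do all estimates derived from them. In particular, $\eta$ is globally defined.

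\medskip
{\bf ii) Interior decay and scattering.} For $|y|\le t/2$ the variable $\alpha$ is bounded and $\tau\simeq t$. Also
$$
\pa_t=\cosh\alpha\,\pa_\tau-\tau^{-1}\sinh\alpha\,\pa_\alpha,\qquad
\pa_y=-\sinh\alpha\,\pa_\tau+\tau^{-1}\cosh\alpha\,\pa_\alpha .
$$
Thus assertion (ii) follows from Lemma \ref{lempoint}.

The group $e^{\tau\D}$ is unitary and $W^{1,1}\subset L^2$. So Lemma \ref{lemres} shows that $e^{-\tau\D}W$ converges in $H^1(\R_\alpha,L^2)$ to a limit $W_\infty$, with an error $\mathcal O(\delta\tau^{-1/15})$. The difference
$$
\tau^{1/2}(\eta_\tau,\eta_x)-W=\tau^{1/2}\big((F_1-\eta/(2\tau),0)-n\big)
$$
is $\mathcal O(\delta\tau^{-1/3})$ in the same space, by \eqref{Fest}, \eqref{etaest} and \eqref{nest}. This proves (iii).

\medskip
{\bf iii) Cartesian derivatives.} Near $|y|=t$ the hyperbolic frame degenerates. To recover $\pa_t$ and $\pa_y$ there, we move the origin of the hyperbolic coordinates to a point $(t_*,y_*)$ with $-1\le t_*\le-|y_*|$. In the translated variables the hypotheses of the theorem hold with $R-t_*$ in place of $R$. The function $\eta$ is unchanged, $\tau$ does not decrease, and $\pa_\alpha=y\pa_t+t\pa_y$ is replaced by $\pa_\alpha-y_*\pa_t-t_*\pa_y$. Hence, for any finite set of such origins and small $\delta_0$, estimate \eqref{line} gives
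$$
\|\pa_x^i(\pa_\alpha-y_*\pa_t-t_*\pa_y)^l\eta(t,\cdot,y)\|_{L^2}\lesssim\delta\tau^{-1/2+5\nu},\qquad i\le L,\quad l\le L-2 .
$$
This holds for all $t\ge t_0$ and $|y|\le t-1$, since the compact region below the initial hyperboloids is covered by Section \ref{seceq}.

The function inside the norm is a polynomial of degree $l$ in $(t_*,y_*)$. Its coefficients are determined by its values on a finite grid, so they obey the same bound. The coefficients of degree $l$ give all derivatives $\pa_t^j\pa_y^{l-j}$. For $l=2$ those of degree one give $2\pa_\alpha\pa_t+\pa_y$ and $2\pa_\alpha\pa_y+\pa_t$. Thus
\begin{equation}\label{cart}
\sum_{j\le L-2}\|\nabla^j\eta\|_{H^1(\R_x)}+\sum_{j\le1}\|\pa_\alpha\nabla^j\eta\|_{L^2(\R_x)}\lesssim\delta\tau^{-1/2+5\nu}.
\end{equation}

\medskip
{\bf iv) Uniform decay.} By symmetry let $0\le y\le t-1$. Set $\pa_\pm=\pa_t\pm\pa_y$ and $d=(t-y)/(t+y)$. From $\pa_+=2(t+y)^{-1}\pa_\alpha+d\,\pa_-$ and \eqref{cart} we get
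\begin{equation}\label{good}
\|\pa_+(\eta,r,\pa_-\eta)\|_{L^2(\R_x)}\lesssim d\,\delta\tau^{-1/2+5\nu}.
\end{equation}
Equation \eqref{eta} can be written as
$$
\pa_x\big(\rho(1-J^{-2})\big)=\pa_+\Big(\frac{\rho\,\pa_-\eta}J\Big)+\pa_-\Big(\frac{\rho\,\pa_+\eta}J\Big)-\pa_x\Big(\frac{\rho\,\pa_+\eta\,\pa_-\eta}{J^2}\Big).
$$
We multiply by $-\eta$, integrate in $x$, and integrate the two $x$-derivatives by parts. The left hand side gives $\int\rho(1-J^{-2})r\,dx\simeq\|r\|_{L^2}^2$. Every term on the right contains one of the factors in \eqref{good}. With \eqref{cart} we conclude that $\|r\|_{L^2}^2\lesssim d\,\delta^2\tau^{-1+10\nu}$. Since $d^{1/2}\tau^{-1}=(t+y)^{-1}$,
$$
\sup_x|\eta|^2\le2\|\eta\|_{L^2}\|r\|_{L^2}\lesssim\delta^2d^{1/2}\tau^{-1+10\nu}\le\delta^2t^{-1+10\nu}.
$$
By \eqref{cart}, all derivatives of $\eta$ up to order $L-2$ are $\mathcal O(\delta)$. Interpolation on unit cubes in $(t,x,y)$, together with \eqref{param}, gives
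$$
|\nabla\eta|\lesssim\delta\,t^{-(\frac12-5\nu)(1-\frac1{L-2})}\le\delta\,t^{-1/2+\kappa}.
$$
This proves (i). Finally, at the point $(t,x+\eta,y)$ we have $u-U=U(x)-U(x+\eta)$ and $\nabla u=U'(x)J^{-1}(-\eta_t,1,-\eta_y)$. So (i) implies \eqref{decay}, and Theorem \ref{main} is proved. \hfill$\square$

\section{Discussion}\label{secdisc}

By Lorentz invariance the wave train need not be at rest.

\begin{theorem}\label{moving}
Let $U$ be a kink train, $|c|<1$, and $U_c(t,x)=\pm U((x-ct)/\sqrt{1-c^2})$. For $R\ge1$ and $\kappa\in(0,1/2)$ there are $M'\in\N$, $\delta_0>0$ and $C>0$ with the following property. Let $u$ solve \eqref{sg}. Suppose that at $t=0$ the Cauchy data of $u-U_c$ are smooth, supported in $x^2+y^2\le R^2$, and of size $\delta\le\delta_0$ in $H^{M'}\times H^{M'-1}$. Then
$$
\sup_{x,y}\big(|u-U_c|+|\nabla(u-U_c)|\big)\le C\delta(1+t)^{-1/2+\kappa},\qquad t\ge0 .
$$
\end{theorem}

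\begin{proof}
By the symmetry $u\mapsto-u$ we may take the upper sign. The solution exists for all $t\in\R$, and $u-U_c$ is supported in $x^2+y^2\le(R+|t|)^2$. Let $t'=(t-cx)/\sqrt{1-c^2}$ be the time in the rest frame of $U_c$. The plane $t'=0$ meets the support in a compact set. For $M'=2M+2$, the derivatives of $u-U_c$ up to order $2M$ are $\mathcal O(\delta)$ on this set, as on any fixed compact set. So Theorem \ref{main} applies in the rest frame, after a shift of time. The assertion follows because $t'\simeq t$ on the support for large $t$.
\end{proof}

Our results have three limitations.

First, the perturbations are compactly supported, and $\delta_0$ depends on $R$. The theorems therefore do not cover modulations of width $1/\varepsilon$ whose wave number varies by an amount independent of $\varepsilon$. For those, \eqref{wh} suggests wave breaking.

Second, the sine enters essentially through the identities \eqref{ids}. They exclude inflection points away from $\omega=0$ in Lemma \ref{lemdisp}, and they produce the cancellation in Lemma \ref{lemnf}. For a general periodic potential we expect further inflection points and genuine three-wave resonances, and we leave that case open.

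Third, the proof uses the factor $\tau^{-1/2}$ gained from spreading in the $y$-direction. It says nothing about one space dimension, where solitary waves may travel on the periodic background, cf.\ \cite{BdR26} for the KdV equation.

\end{document}
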